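# Locally trivial algebraic approximations of normal varieties of algebraic codimension at most three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a normal compact complex variety $X$ in the Fujiki class $\mathcal C$ with $a(X)\ge\dim X-3$ has a locally trivial deformation in which the Moishezon varieties are dense. The singularities are otherwise arbitrary, and the deformation can be made equivariant for any finite group action. This extends Lin's theorem on threefolds with rational singularities. By examples of Voisin and Jiang, the bound is optimal and normality cannot be dropped.

## 1. Introduction

### 1.1. The Kodaira problem for normal varieties

An *algebraic approximation* of a compact complex variety $X$ is a proper flat deformation $\mathcal X\to\Delta$ whose Moishezon fibres lie over a dense subset of $\Delta$. It is *locally trivial* if $\mathcal X$ is a product over $\Delta$ near each point of $X$.

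Kodaira found algebraic approximations for all compact Kähler surfaces [Kod]. Voisin showed that they need not exist in dimension at least 4 [Voi]. Lin settled dimension 3: a threefold in the Fujiki class $\mathcal C$ with rational singularities has an algebraic approximation [Lin1, Theorem 1.3].

We remove the rationality assumption, obtain local triviality, and replace the dimension by the algebraic codimension $\dim X-a(X)$.

**Theorem 1.1.** *Let $X$ be a normal compact complex variety in the class $\mathcal C$ with $a(X)\ge\dim X-3$, and let $G$ be a finite group acting on $X$. Then $X$ has a $G$-equivariant locally trivial algebraic approximation.*

In particular the theorem applies to every normal threefold in $\mathcal C$. With rational singularities, being Kähler is stable under small deformations [Bin2], and Moishezon Kähler varieties are projective [Nam]. This gives the next statement, whose smooth case answers [Lin1, Question 7.1] in the negative.

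**Corollary 1.2.** *A compact Kähler variety with rational singularities and algebraic codimension at most 3 has a locally trivial deformation in which projective varieties are dense.*

Both hypotheses of Theorem 1.1 are needed. The product of one of Voisin's fourfolds with a projective space has algebraic codimension 4 and no algebraic approximation (see [Lin1, §7.2]). Jiang constructed a threefold in $\mathcal C$ with normal crossings and no algebraic approximation [Jia].

In arbitrary dimension, the closest earlier result is Lin's theorem for rational singularities and algebraic codimension 1 [Lin2]. Locally trivial approximations were constructed by Bakker, Guenancia and Lehn for klt Kähler varieties with numerically trivial canonical class [BGL], and by Hacon and Wang for canonical singularities and nef canonical class [HW]. Theorem 1.1 assumes nothing about the canonical class.

### 1.2. The general approach

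Lin uses rational singularities to push deformations down from a resolution. We instead construct deformations that are trivial near every fibre of the resolution.

A *marked variety* is a $G$-equivariant diagram
$$\mathfrak X=(X\leftarrow X'\xrightarrow{h}B_0),$$
where $X$ is normal, $X'$ is a compact Kähler resolution, and $h$ is a surjection onto a projective variety of dimension at least $\dim X-3$. Algebraic reduction provides a marking for the variety in Theorem 1.1. A *deformation of $\mathfrak X$* is an equivariant deformation of the diagram that fixes $B_0$ and is locally trivial on $X$.

A *cover* of $\mathfrak X$ is a generically finite surjection $M\to X'$ from a compact Kähler manifold. It is *Galois* if it is equivariant for a surjection of finite groups $\Gamma\to G$, with kernel $\Gamma_0$, such that $M/\Gamma_0\to X'$ is bimeromorphic. Every cover is dominated by a Galois cover.

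### 1.3. Bimeromorphic models

Call a manifold *basic* if it is a K3 surface of algebraic dimension 0, or a simple non-algebraic torus of dimension 2 or 3.

A fibration $f:M\to Y$ of relative dimension $d$ is a *group fibration* if it has commuting, generically independent, meromorphic vertical vector fields $e_1,\dots,e_d$ that are holomorphic over a Zariski open set $Y^\circ$. Let $M^\circ\subset f^{-1}(Y^\circ)$ be the set where they are independent. Each $M^\circ_y$ is then an orbit, isomorphic to $\mathbf C^d/H_1(M_y^\circ,\mathbf Z)$.

**Proposition 1.3.** *If $X$ is not Moishezon, then $\mathfrak X$ has a Galois cover $M$ of one of the following types. Here $B$ is the base of the algebraic reduction of $M$, and the fibrations are $\Gamma$-equivariant.*

- **(S)** *$M$ has a projective fibration over a basic manifold $S$.*
- **(E)** *There is an elliptic fibration $f:M\to Y$, with $Y$ generically finite over $B\times S$ for a basic surface $S$.*
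- **(C)** *The algebraic reduction $f:M\to Y=B$ is a group fibration. The variation $H_1(M_y,\mathbf Q)$ is the direct sum of a polarizable and a constant variation. If it is not polarizable, it equals $H_1(M^\circ_y,\mathbf Q)$.*
- **(L)** *Over a Zariski open subset of $Y=B$, the algebraic reduction $f$ is $\mathbf P(\mathcal O\oplus L)\to A\to B$. Here $A\to B$ is a compact Kähler principal bundle under a non-algebraic 2-torus $T$, and $L$ is a line bundle on $A$ with $c_1(L|_T)$ degenerate. The zero and infinity sections are the only proper subvarieties of $M$ dominating $B$.*

*If some cover dominates a basic manifold, we can take type (S) or (E).*

### 1.4. Deformations of the models

**Proposition 1.4.** *If $\mathfrak X$ has a cover of type (E), it has arbitrarily small deformations with a cover of type (S). If it has a cover of type (C) or (L), it has arbitrarily small deformations that have larger algebraic dimension or have a cover dominating a basic manifold.*

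**Proposition 1.5.** *If $\mathfrak X$ has a cover of type (S), it has arbitrarily small Moishezon deformations.*

For Proposition 1.4 we reglue by translations, as in the tautological families of [Kod, Cla, Lin1, Lin2]. On an arbitrary model the translation fields have poles. We take the gluing classes from the unipotent radical of the Mumford–Tate group, and show that along each divisor they involve only fields without poles. For Proposition 1.5 we lift a deformation of $S$ order by order. This extends the treatment of $\mathbf P^1$-bundles in [Lin1, §5].

### 1.5. Organization of the article

Section 2 contains general results. Propositions 1.3, 1.4 and 1.5 are proved in §§3, 4 and 5. Theorem 1.1 is deduced in §6.

## 2. Preliminaries and general results

### 2.1. Basic notions

Varieties and subvarieties are irreducible. *General* means outside countably many proper analytic subsets. A superscript $\circ$ denotes a dense Zariski open subset, shrunk when necessary. A subvariety is *horizontal* if it dominates the base, and *vertical* otherwise. A fibration is *Moishezon* if it is bimeromorphic to a projective one.

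We use these facts about the class $\mathcal C$.

- **(F1)** Cycle spaces have countably many irreducible components, all compact and in $\mathcal C$ [Fuj1].
- **(F2)** A fibration with Moishezon base, Moishezon general fibre and a multisection has Moishezon total space [Cam1].
- **(F3)** Relative algebraic reductions, rational quotients and Albanese maps exist. A fibration whose general fibre is Moishezon of irregularity 0 is Moishezon [Cam2, Cam3, Fuj2].
- **(F4)** A non-uniruled compact Kähler threefold has $\kappa\ge0$ [HP]. If also $a=0$, it is bimeromorphic to a finite quotient of a torus [Lin1, Proposition 1.11].

**Lemma 2.1.** *Let $D$ be a compact variety and $P\to D^\circ$ a principal bundle under a linear algebraic group $J$. Let $\varphi$ be an equivariant map from $P$ to an algebraic $J$-variety, with $P$ and $\varphi$ meromorphic over $D$. After shrinking $D^\circ$, the values of $\varphi$ over a general fibre of the algebraic reduction of $D$ lie in one orbit.*

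*Proof.* Invariant rational functions separate the orbits in a dense open subset of the Zariski closure of the image [Ros]. They induce meromorphic functions on $D$. ∎

### 2.2. A complete family

**Proposition 2.2.** *A marked variety has a deformation over a complex space $\Delta$ that is complete at every point of $\Delta$.*

*Proof.* The Kuranishi families of $X$ and $X'$ are complete at all points near the origin [Gra, Bin1]. By [FK], $\mathrm{Def}(X)$ contains a largest subspace germ $\Delta'$ over which the family is locally trivial. We check that $\Delta'$ has the same maximality property at its nearby points.

Let $I$ be its ideal, and choose finitely many local trivializations $U\times\Delta'$. Over the subspace defined by $I^2$, the family differs from the product by sections of $\mathcal T^1_U\boxtimes I/I^2$. Their Taylor coefficients at points of $U$ are sections of $I/I^2$.

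Let $t\in\Delta'$ and $I_t^2\subset I'\subset I_t$. The family is locally trivial over the subspace defined by $I'$ exactly when these coefficients lie in $I'/I_t^2$. The choice of trivializations does not matter, because formal automorphisms of a trivial deformation are exponentials and therefore lift. By maximality, the coefficients generate $I/I^2$ at the origin, hence nearby. Nakayama's lemma gives maximality at nearby $t$.

Over $\Delta'\times\mathrm{Def}(X')$, the two morphisms and the group actions are parametrized by a locally closed subspace $\Delta$ of a product of relative Douady spaces [Pou]. This family is complete everywhere. After shrinking $\Delta$, all its members are marked varieties. ∎

### 2.3. Hodge theory

Let $U$ be Zariski open in a compact Kähler manifold, with normal crossing boundary. A *variation* is an admissible rational variation of mixed Hodge structure that has an integral lattice and is graded-polarizable over $\mathbf R$. The word *polarizable* alone means polarizable over $\mathbf Q$.

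Our variations have types among $(-1,0),(0,-1),(-1,-1)$. When local monodromies are unipotent, $\mathcal V$ denotes the canonical extension of $V$, and $N$ its residue along a boundary component. We use the following standard results [CKS, KK, Del, SZ, Kas, Sai]; see also [FF] for Kähler families.

**(H1)** The groups $H^k(U,V)$ carry functorial mixed Hodge structures, with Hodge filtration computed by the logarithmic de Rham complex. In particular, $F^1H^1(U,V)$ is the space of closed logarithmic 1-forms with values in $F^0\mathcal V$.

If $V$ is pure of weight $-1$, its monodromy is semisimple, and
$$I(U,V):=W_0H^1(U,V)$$
is intersection cohomology. It consists of the classes that are locally trivial at general points of the boundary, and it does not change when $U$ shrinks. It is polarizable if $V$ is polarizable and $U$ is quasi-projective.

**(H2)** For such a pure $V$ and a boundary component $D$, put $V_D=\ker N/\operatorname{im}N$. This is a variation of weight $-1$ on $D^\circ$, polarizable if $V$ is, and $\operatorname{im}N$ has type $(-1,-1)$. Specialization is a morphism of Hodge structures
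$$\mathrm{sp}:I(U,V)\to I(D^\circ,V_D).$$

**(H3)** The first homology groups of the Zariski open fibres of a Kähler fibration form a variation. Let $D$ dominate a divisor of the base, and let $\Phi^\circ$ be a subvariety of a fibre of $D^\circ$. Pushing multiples of loops into nearby fibres gives a morphism from $H_1(\Phi^\circ,\mathbf Q)$ to the limit mixed Hodge structure, with image in $\ker N$.

### 2.4. The unipotent radical and tautological classes

Consider the Tannakian category generated by all pure rational Hodge structures, polarizable or not. Let $\mathfrak u$ be the Lie algebra of the pro-unipotent radical of its group. It acts functorially on every Hodge structure $E$, and by derivations on tensor products. Its image in $\operatorname{End}E$ is a Hodge substructure. Moreover, $E$ is semisimple if and only if $\mathfrak uE=0$.

Call a variation $V$ of weight $-1$ *tame* if it is a quotient of $V_1\oplus V_0$, with $V_1$ polarizable and $V_0$ constant. The pointwise action of $u\in\mathfrak u$ is then a flat endomorphism $u_V$. Put
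$$\delta_u=u-(u_V)_*\quad\text{on } I(U,V).$$
This operator commutes with pullbacks, morphisms of variations and specialization.

**Lemma 2.3.** *We have $\delta_u=0$ on $I(R^\circ,V)$ in each of these cases:*

1. *$R$ is Moishezon and $V$ is tame;*
2. *$R$ is generically finite over $B\times S$, with $B$ projective and $S$ a basic surface, and $V$ has rank at most 2.*

*Proof.* (1) By semisimplicity of monodromy, $I(R^\circ,V)$ is a quotient of $I(R^\circ,V_1)\oplus (H^1(R)\otimes V_0)$, for a smooth model $R$. Both $I(R^\circ,V_1)$ and $H^1(R)$ are polarizable, so $u$ kills them.

(2) Here $V$ is polarizable, so $u_V=0$. Let $R_s$ and $S'$ be components of general fibres over $S$ and over $B$. A class vanishing on $R_s$ comes from the Stein factorization of $R\dashrightarrow S$, with coefficients in a direct summand of $V$. Since $S'$ is a multisection, $I(R^\circ,V)$ embeds in $I(R_s^\circ,V)\oplus I(S'^\circ,V)$.

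The first summand is polarizable. As $a(S')=0$, the $j$-invariant is constant on $S'$, so $V$ becomes constant on a finite cover $S''$. The second summand thus embeds in $H^1(S'')\otimes V$. This is semisimple, because $H^1(S'')$ is zero or simple. ∎

Let $f:M\to Y$ be a fibration of compact Kähler manifolds, smooth on $M^+=f^{-1}(Y^\circ)$. Let $V''$ be a nonzero quotient of the variation $V=H_1(M_y,\mathbf Q)$, and $A''\to Y$ the corresponding quotient of the relative Albanese. We omit pullbacks of coefficients from the notation.

A class in $I(M^+,V'')$ is *tautological* if it restricts to the projection $V_y\to V''_y$ on each fibre. Such classes exist, by degeneration of the Leray spectral sequence and strictness of weights. They form an affine space under $I(Y^\circ,V'')$. Hence they are the pullbacks of the tautological classes of $A''$.

**Lemma 2.4.** *Suppose that some rational tautological class is a Hodge class, as happens when $A''$ has a section. If $V''$ is polarizable, then $A''\to Y$ is Moishezon. If $V''=H_1(T'',\mathbf Q)$ is constant, there is a morphism $M\to T''$ that is nonconstant on general fibres of $f$.*

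*Proof.* Given a section, the unique tautological class vanishing on it is Hodge.

In the polarizable case, square the class using the polarization. This gives a Hodge class in $W_2H^2$ of the smooth part of $A''\to Y$, which is ample on the fibres up to sign. Any rational lift to a Kähler compactification is Hodge, since the kernel of restriction is spanned by divisor classes. The Lefschetz theorem gives a relatively big line bundle.

In the constant case, a multiple of the Hodge class in $H^1(M)\otimes V''$ is a homomorphism $\operatorname{Alb}M\to T''$. ∎

## 3. Bimeromorphic models

This section follows the methods of Fujiki [Fuj3] and Campana [Cam2].

### 3.1. Covers dominating a basic manifold

Suppose that a Galois cover $M$ dominates a basic manifold $S$. A subvariety of $B\times S$ dominating $S$ is a product, because meromorphic maps from $S$ to Chow varieties are constant. Thus $M\dashrightarrow B\times S$ is dominant, of relative dimension at most 1.

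If $M$ is Moishezon over $S$, replace $S$ by the minimal model of the Stein factorization. This is again basic. The general fibres are the maximal Moishezon subvarieties through general points, so $\Gamma$ acts on $S$. An equivariant modification of $M$ is of type (S).

Otherwise $S$ is a surface, and the Stein factorization over $B\times S$ is a non-Moishezon fibration in curves. It is therefore elliptic. It is equivariant, since its fibres are the only curves through general points that are contracted in $B$. This is type (E).

### 3.2. The relative Albanese map

For the rest of §3, assume that no cover dominates a basic manifold. For a cover $M$, let $f:M\to B$ be its algebraic reduction and $g:M\to A$ its relative Albanese map. Put $V=H_1(M_b,\mathbf Q)$ and $q=q(M_b)$. No cover dominates a Moishezon variety of dimension greater than $\dim B$.

**Lemma 3.1** (compare [Cam4]). *No cover dominates the total space of a fibration whose general fibre is bimeromorphic to a K3 surface of algebraic dimension 0.*

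*Proof.* The monodromy invariants in $H^2$ of the fibre form a constant rational Hodge structure containing a Kähler class. The fibre is not projective, so this structure contains $H^{2,0}$. The period is therefore constant. By the Torelli theorem, the general fibres are bimeromorphic to one K3 surface $S$. Since $\operatorname{Aut}S$ is discrete, (F1) applied to graphs trivializes the fibration bimeromorphically after a generically finite base change. A cover would then dominate $S$. ∎

**Lemma 3.2.** *Let $C$ be a horizontal subvariety of a torus fibration over a projective base. After a finite base change and passage to a component, $C$ is invariant under a family of subtori $T_1$ such that $C/T_1$ is Moishezon.*

*Proof.* Make the general fibre of $C$ irreducible and let $T_1$ be its connected stabilizer. The fibres of $C/T_1$ are of general type [Uen, Theorem 10.9], so the relative canonical bundle is relatively big. ∎

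**Lemma 3.3.** *The map $g$ is surjective. After a finite base change, $V$ is the sum of a polarizable and a constant variation; if $q\le2$, it is polarizable or constant. The fibration $A\to B$ has no proper horizontal subvariety.*

*Proof.* Apply Lemma 3.2 to $C=g(M)$. Then $\dim C/T_1=\dim B$, so $C_b$ is a translate of a subtorus. It generates $A_b$, hence equals $A_b$. In particular $q\le3$.

Suppose that $V$ is not polarizable. The invariant part of $\bigwedge^2V^\vee$ contains a real polarization but no rational one. It therefore contains a nonzero flat $(2,0)$-form, and the Hodge bundle contains a flat subbundle $U$ of rank 2. If the whole Hodge bundle is flat, the monodromy is unitary and integral, hence finite.

Otherwise $q=3$ and $V_{\mathbf C}=U\oplus\overline U\oplus V'$, with $V'$ irreducible, non-unitary and symplectic of rank 2. Every Galois conjugate of $V'$ is self-dual and occurs with multiplicity one. Since $\overline U\simeq U^\vee$, no such conjugate is $U$ or $\overline U$. So $V'$ and its complement are rational. The former is polarizable, having rank 2, and the latter has finite monodromy.

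Finally, by Lemma 3.2 a proper horizontal subvariety gives a multisection of a nonzero quotient of $A$. It thus gives one of a quotient $A''$ with $V''$ simple. After base change, $V''$ is polarizable or is the homology of a basic torus. Lemma 2.4 gives a contradiction in both cases. ∎

Thus $g$ is smooth over $B^\circ$. Its fibres $\Psi$ are connected, by the universal property of the Albanese map. From now on we choose $M$ Galois with $q$ maximal among all covers.

**Lemma 3.4.** *We have $q>0$ and $q(\Psi)=0$, and $g$ is Moishezon.*

*Proof.* Suppose $q=0$. The relative algebraic reduction of $f$ is Moishezon by (F3), so $a(M_b)=0$. If $M_b$ is a surface or is uniruled, then $M_b$ or its rational quotient is bimeromorphic to a K3 surface. This contradicts Lemma 3.1.

Otherwise (F4) applies, and some $f_*K_M^{\otimes m}$ has a nonzero meromorphic section. Extracting its $m$-th root gives a cover with $p_g(M_b)>0$. The new fibre is bimeromorphic to a quotient of a 3-torus by a finite group with linear part in $\mathrm{SL}_3$. Being non-algebraic, it has a nonzero holomorphic 2-form. The group therefore fixes a nonzero tangent vector, and so a nonzero 1-form. This contradicts the maximality of $q$.

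The period map of $H^1(\Psi)$ on the universal cover of $A_b$ is constant, by Liouville's theorem. Its monodromy along $A_b$ is thus finite, and the level-3 cover of $A^\circ$ kills it. The resulting fibres have irregularity $q+q(\Psi)$. Hence $q(\Psi)=0$.

By (F3), it remains to exclude that $\Psi$ is a non-algebraic surface. Lemma 3.1 excludes $a(\Psi)=0$. If $a(\Psi)=1$, the relative algebraic reduction of $g$ is a $\mathbf P^1$-fibration over $A$. Its divisors dominating $A$ have total degree at most 2: three sections on a cover would define, by cross-ratio, a meromorphic function nonconstant on the fibres.

So the elliptic fibration $\Psi\to\mathbf P^1$ has at most two singular fibres. Its $j$-invariant is then constant, and each singular fibre of its relatively minimal model has Euler number at most 10. Thus $\chi(\mathcal O_\Psi)\le1$ and $p_g(\Psi)=0$. This makes $\Psi$ projective, a contradiction. ∎

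### 3.3. Proof of Proposition 1.3

If $\Psi$ is a point, a meromorphic frame of $f_*T_{M/B}$ exhibits type (C). Assume $\dim\Psi>0$.

**Case 1: $V$ is polarizable.** Modify $M$ so that $g$ is projective, with relatively ample bundle $\mathcal O(1)$. The Jacobian fibration of $A\to B$ is Moishezon by (F2). Let $\Theta$ be a line bundle on it that is ample on general fibres. For $x\in A_b$ and large fixed $k$, the bundle
$$L_x=\mathcal O(1)|_{M_b}\otimes(g-x)^*\Theta^{\otimes k}$$
is ample. As $x$ varies, it runs through a component of $\operatorname{Pic}M_b$.

Apply Lemma 2.1 over $A$ to the Hilbert points of the embeddings defined by a power of $L_x$. The resulting polarized varieties are isomorphic for general $x\in A_b$. So $\operatorname{Aut}^0M_b$ has an open orbit on a component of $\operatorname{Pic}M_b$. Its linear part acts trivially there, so $\operatorname{Aut}^0M_b$ surjects onto the Albanese torus. Its connected centre does too [Ros].

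By (F1), the orbit closures of these centres define a meromorphic quotient of $M$ over $B$. The fibres of this quotient over $B$ are Moishezon of irregularity 0. By (F3) they are points. A meromorphic frame of the centre of $f_*T_{M/B}$ now exhibits type (C).

**Case 2: $V$ is not polarizable.** Then $\Psi=\mathbf P^1$, and after base change $V=H_1(T,\mathbf Q)$ for a non-algebraic 2-torus $T$. Over $B^\circ$, the variety $A$ is finite étale over the principal bundle $B\times_{\operatorname{Alb}B}\operatorname{Alb}M$. A further base change removes the vertical ramification, so we may assume that $A\to B$ is a principal $T$-bundle.

We first find a divisor of $M$ dominating $A$. Let $E=g_*T_{M/A}$. Its restriction $E_b$ to a general $A_b$ is a self-dual bundle of rank 3. A point $x\in A_b$ identifies $A_b$ with $T$. Taking the determinant of the Fourier–Mukai transform then defines a holomorphic map $A\to\operatorname{Pic}\widehat T$. It is equivariant for multiplication by $\pm\chi(E_b)$ on $T$. If $\chi(E_b)\ne0$, its fibres are multisections, contrary to Lemma 3.3. Hence $c_2(E_b)=0$.

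Fix a Kähler class. If $E_b$ is unstable, self-duality shows that its maximal destabilizing subsheaf is a line bundle. If $E_b$ is semistable, its Jordan–Hölder factors have $\mathrm{ch}_2\le0$, by the Bogomolov–Lübke inequality and the Hodge index theorem. Equality must hold, so they are unitary flat, and hence of rank 1.

In either case, finitely many line bundles realize the maximal slope in $E_b$, and at least one does. Their maps to $E_b$ define divisors of relative degree 2 in $M_b$. These divisors fill finitely many projective spaces, which are connected components of the space of divisors. By (F1) and (F3), the corresponding relative cycle space has a multisection. This gives the required divisor.

As in Lemma 3.4, the divisors dominating $A$ have total degree at most 2. They are the only proper horizontal subvarieties of $M$. After a double cover we may assume that they are sections, disjoint over $B^\circ$.

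If there are two, then $M=\mathbf P(\mathcal O\oplus L)$ over $B^\circ$. Restriction of $L$ to pointed fibres gives a map $A\to\operatorname{Pic}T$. If $c_1(L|_T)$ were nondegenerate, the fibres of this map would be multisections. So we have type (L).

If there is one, its complement is an affine bundle under a line bundle $L$. Its class in $H^1(A_b,L)$ is nonzero for general $b$. Otherwise, $B$ being projective, it would have a meromorphic section.

Suppose $c_1(L|_T)\ne0$. The line bundles in this class with $H^1\neq0$ are trivial on the kernel of $c_1$, and form one $T$-orbit of positive dimension. Each general $A_b$ maps onto this orbit. The fibres of $A\to\operatorname{Pic}T$ then contradict Lemma 3.3. Hence $c_1(L|_T)=0$, and $L|_{A_b}$ is trivial. The affine bundle is therefore a commutative group, a nonsplit extension of $T$ by $\mathbf C$, with Lie algebra $H^0(M_b,T_{M_b})$. This is type (C).

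All the base changes of $B$ can be taken Galois over $B/\Gamma$. ∎

## 4. Proof of Proposition 1.4

Let $f:M\to Y$ be of type (E), (C) or (L), and put $V=H_1(M_y,\mathbf Q)$. In types (E) and (C), also put $H=H_1(M_y^\circ,\mathbf Q)$, where $M^\circ=M^+$ in type (E). Then $V=H/W_{-2}H$. A loop in an orbit determines a periodic vertical vector field, which gives a linear map
$$\mathrm{per}:H_{\mathbf C}\to T_{M^\circ}.$$
After a level-3 base change and a functorial resolution, the boundary has simple normal crossings and local monodromies are unipotent.

When studying the general point of a vertical divisor $D$, we may modify $M$ and $Y$ so that $f(D)$ is a divisor, by flattening.

### 4.1. A gluing construction

A *gluing datum* consists of the following $\Gamma$-equivariant objects:

- a simple normal crossing divisor $\bigcup D_i\subset M$;
- a complex local system $K$ on its complement, with unipotent local monodromy and canonical extension $\mathcal K$;
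- an antilinear map $\rho$ from $K$ to mutually commuting holomorphic vertical vector fields;
- a closed invariant form $\beta\in H^0(M,\Omega^1_M\otimes\mathcal K)$.

We require two conditions.

- **(a)** The restriction of $\beta$ to $D_i^\circ$ takes values in a local subsystem $K_i\subset\ker N_i$ such that $\rho(K_i)$ has no pole along $D_i$.
- **(b)** The form $\beta$ vanishes on the smooth locus of every Moishezon subvariety of $M$.

**Lemma 4.1.** *A finite-dimensional vector space of such forms defines deformations $M_\beta\to Y$ of $f$, for small $\beta$, depending holomorphically on $\bar\beta$. They induce a deformation of $\mathfrak X$.*

*Proof.* Near $p\in M$, choose coordinates and a frame with $\nabla=d+\sum N_i\,dz_i/z_i$, the $N_i$ being constant. Let $\epsilon$ be the Euler field. The operator $\nabla_\epsilon=\epsilon+\sum N_i$ is invertible on sections vanishing at $p$. By Cartan's formula, $b_p=\nabla_\epsilon^{-1}\iota_\epsilon\beta$ is the unique germ satisfying
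$$\nabla b_p=\beta,\qquad b_p(p)=0.$$

Since $\beta$ has no residue, $b_p|_{D_i}$ lies in $\ker N_i$. Modulo $K_i$, it is a flat section of a canonical extension that vanishes at $p$. It is therefore zero. So $b_p|_{D_i^\circ}$ takes values in $K_i$.

Let $\pi:M\to X$ be the given map. The components of its fibres are Moishezon, by Hironaka's Chow lemma. By (b), $b_p$ is flat along every arc through $p$ in $\pi^{-1}(\pi(p))$. It therefore vanishes on this fibre near $p$. By uniqueness, the germs $b_p$ for $p\in\pi^{-1}(x)$ glue to a primitive $b_x$ on $\pi^{-1}(U_x)$, for a neighbourhood $U_x$ of $x$.

Choose a finite $G$-stable cover by such neighbourhoods. The sections $c_{xx'}=b_x-b_{x'}$ are flat and lie in $K_i$ along $D_i^\circ$. So the fields $\rho(c_{xx'})$ are holomorphic in codimension 1, and hence on all of $\pi^{-1}(U_x\cap U_{x'})$.

These fields form an equivariant cocycle and commute. They descend to $X'$ and to $X$, because $\mathcal O_X=(\pi_*\mathcal O_M)^{\Gamma_0}$ by normality, and likewise for $X'$. Being vertical, they preserve $h$. After slightly shrinking the cover, we reglue all three spaces by their time-one flows. ∎

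### 4.2. Periodic vector fields along a divisor

The first step of the next proof is a version of the local homogeneity argument of Gromov and Dumitrescu (see [Dum]), carried out along the polar divisor.

**Lemma 4.2.** *Let $f:M\to Y$ be a group fibration of compact Kähler manifolds. Assume that $\Omega^1_Y$ is generically spanned by holomorphic 1-forms and differentials of meromorphic functions. Let $D$ be a prime divisor dominating a divisor of $Y$, and suppose that $f$ contracts the general fibre $\Phi$ of the algebraic reduction of $D$. Then $\mathrm{per}$ maps the image of $H_1(\Phi^\circ,\mathbf Q)$ to fields without pole along $D$.*

*Proof.* **Step 1: formal symmetries.** Let $\mathcal T$ consist of the $e_i$ and the pullbacks of finitely many functions and forms as in the hypothesis. Over $D^\circ$, consider the bundle of jets of coordinate systems on $M$ whose first coordinate defines $D$. Truncated Laurent expansions of $\mathcal T$ give an equivariant meromorphic map to a representation of the jet group. By Lemma 2.1, its orbit is constant along $\Phi$.

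Let $x\in\Phi$ be general and $\eta\in T_x\Phi$. Differentiating, we get jets of vector fields with value $\eta$ that preserve $\mathcal T$ to any given order. They form an inverse system of nonempty finite-dimensional affine spaces. So there is a formal field $\hat v$ with $\hat v(x)=\eta$ that preserves $\mathcal T$.

This field is vertical. It kills the chosen functions, and for a chosen closed form $\alpha$, the function $\alpha(\hat v)$ is constant, equal to $\alpha(\eta)=0$.

**Step 2: lifting loops.** Restrict to the preimage of a disc transversal to $f(D)$ at $f(\Phi)$. Near $\Phi^\circ$, the map to the disc is a power of a local equation $\tau$ of $D$. We may replace loops by multiples, so we work on a finite cover where $\tau$ is single-valued.

Let $\mathfrak z$ be the space of fields $\sum a_i(\tau)e_i$ without pole along $\tau=0$, where the $a_i$ are meromorphic germs. It contains $\tau^ke_i$ for large $k$. A formal field that kills $\tau$ and commutes with the $e_i$ has the same form, with $a_i\in\mathbf C((\tau))$. Truncation approximates it to any order by elements of $\mathfrak z$.

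By Step 1, the values of $\mathfrak z$ contain $T_x\Phi$ at general $x$. By continuity, they do so wherever their rank on $\Phi^\circ$ is maximal. Move a given loop $\gamma$ into this open set, and write $\gamma'(s)=v_s(\gamma(s))$ for a smooth path $v_s$ in a finite-dimensional subspace of $\mathfrak z$. The flow of $v_s$ gives a germ of automorphism $\phi$ at $x=\gamma(0)$ that preserves $\tau$ and the $e_i$.

**Step 3: closing the lifts.** The formal automorphisms at $x$ preserving $\tau$ and the $e_i$ form a pro-algebraic group. It has finitely many components, because the kernel of its action on the tangent space is pro-unipotent. Its Lie algebra is abelian by Step 2. So after replacing $\gamma$ by a multiple, $\phi=\exp\hat w$ for an element $\hat w$ of this Lie algebra.

Approximate $\hat w$ by $w\in\mathfrak z$. Then $w(x)=0$ and $\exp(-w)\phi\equiv\mathrm{id}\pmod{\tau^n}$, with $n$ as large as we wish.

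Start at a holomorphic section through $x$. Follow the flow of $v_s$, then that of $-w$, and return along a segment of length $O(|\tau|^n)$. This gives loops $\gamma_\tau$ in the nearby fibres that converge to $\gamma$. Their periodic field is
$$\mathrm{per}(\gamma_\tau)=\int_0^1v_s\,ds-w+\sum a_i(\tau)e_i,$$
where the $a_i$ are the integrals over the segment of the coframe dual to the $e_i$. This coframe has poles of bounded order. For large $n$, the last term therefore belongs to $\mathfrak z$.

So the periodic field has no pole on a general slice, and hence none along $D$. ∎

### 4.3. The gluing forms

Let $\theta\in I(M^+,V)$ be a rational tautological class, and put
$$\Lambda=\{\delta_u\theta: u\in\mathfrak u\}\subset I(M^+,V).$$
By Lemma 2.3, $\delta_u$ kills $I(Y^\circ,V)$. So $\delta_u\theta$ does not depend on $\theta$, and is $\Gamma$-invariant. Since $\theta$ is Hodge modulo $I(Y^\circ,V)$, the map $u\mapsto\delta_u\theta$ is a morphism of Hodge structures. Thus $\Lambda$ is a Hodge substructure. We regard elements of $F^1\Lambda$ as forms, by (H1).

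**Lemma 4.3.** *Let $D$ be a vertical prime divisor on a modification of $M$. Let $D\dashrightarrow R$ be a fibration whose general fibre $\Phi$ is contracted by $f$. Assume that $R$ is Moishezon, or that we are in type (E) and $R$ is as in Lemma 2.3(2). Then $\beta\in F^1\Lambda$ has no pole along $D$, and the $V_D$-valued form $\beta|_D$ takes values in the image of $H_1(\Phi^\circ,\mathbf C)$.*

*Proof.* The class of $\beta$ is locally trivial at general points of $D$. So its residue lies in $F^0\cap\operatorname{im}N=0$; this holds for every vertical divisor. Closedness gives $N\beta|_D=0$, and $\beta|_D$ represents $\mathrm{sp}(\beta)$.

The quotient $Q=V_D/\operatorname{im}H_1(\Phi^\circ)$ is the pullback of a tame variation on $R^\circ$. The image of $\mathrm{sp}(\theta)$ in $I(D^\circ,Q)$ vanishes on $\Phi^\circ$, so it comes from $I(R^\circ,Q)$. By Lemma 2.3 it is killed by every $\delta_u$. Hence $\Lambda$ maps to zero in $I(D^\circ,Q)$. By (H1), the image of the form $\beta|_D$ is zero. ∎

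We now attach a gluing datum to each $\beta\in F^1\Lambda$. Moishezon subvarieties of $M$ are vertical: this follows from Lemma 3.3 in types (C) and (L), and holds in type (E) because $Y$ is not Moishezon. Each is dominated by a Moishezon divisor on a blow-up. It is therefore enough to check (b) on such divisors.

### 4.4. Types (E) and (C)

Take $K=H_{\mathbf C}$ and $\rho(k)=\mathrm{per}(\bar k)$.

We first lift $\beta$ to $H$. There is nothing to do if $H=V$. Otherwise $Y$ is projective, $V$ is polarizable and $\delta_u=u$. Consider the connecting morphism
$$\partial:H^1(M^\circ,V)\to H^2(M^\circ,W_{-2}H).$$
Over the members of a good cover of $Y^\circ$, the $V$-torsor defined by $\theta$ lifts to $H$-torsors whose class on the fibres is the identity. These lifts are isomorphic on double overlaps. The discrepancies on triple overlaps are constant along the fibres. So $\partial\theta$ is pulled back from $Y^\circ$, and it lies in a polarizable Hodge structure. Thus $\partial(u\theta)=u\,\partial\theta=0$.

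By strictness, $\beta$ lifts to a closed logarithmic form $\tilde\beta$ with values in $F^0\mathcal H$. Since $F^0\mathcal H\simeq F^0\mathcal V$, this lift is unique, $\Gamma$-invariant and without poles. It remains to check (a) and (b) for $\tilde\beta$.

In type (C), all our fields are holomorphic along horizontal boundary components, so we take $K_i=K$ there. For vertical $D$, let $R$ be its algebraic reduction, and let $K_D\subset\ker N$ be the image of $H_1(\Phi^\circ,\mathbf C)$. It is a mixed Hodge substructure by (H3), and $\rho(K_D)$ has no pole by Lemma 4.2.

The values of $\tilde\beta|_D$ lie in $F^0\cap\ker N$. By Lemma 4.3 and strictness, their images in $V_D$ lift to $F^0K_D$. The kernel of $\ker N\to V_D$ has type $(-1,-1)$, so it meets $F^0$ trivially. Hence $\tilde\beta|_D$ takes values in $K_D$, which proves (a). If $D$ is Moishezon then $K_D=0$, which proves (b).

In type (E), condition (b) follows in the same way with $R=D$. For (a), the components of the general fibre of $D\to f(D)$ have genus 0 or 1.

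In genus 1, the relatively minimal elliptic surface over a transversal disc has a possibly multiple smooth central fibre. Its Jacobian acts on it, so we can take $K_D=K$.

In genus 0, let $R$ be the Stein factorization of $D\to f(D)$. It is generically finite over a divisor in an iterated blow-up of $B\times S$. Centres dominating $S$ are generically products with $S$, and the other centres are Moishezon. So Lemma 4.3 applies to $R$. The image of $H_1(\Phi^\circ)$ in $V_D$ is zero by weights, and therefore $\beta|_D=0$.

### 4.5. Type (L)

Here $V=H_1(T,\mathbf Q)$ and $\theta\in H^1(A)\otimes V$. Write
$$\bar\beta=\sum\bar\alpha_j\otimes v_j,$$
with holomorphic 1-forms $\alpha_j$ on $A$ and $v_j\in\operatorname{Lie}T$.

By the Leray–Hirsch theorem, $H^2(A)$ is spanned by $H^2(B)$ and products of classes of degree 1. So $L$ has a Hermitian metric whose curvature $\Omega$ is the sum of a form from $B$ and a combination of products of holomorphic with antiholomorphic 1-forms. In particular, $\iota_v\Omega$ is antiholomorphic for $v\in\operatorname{Lie}T$.

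Choose $u\in\mathfrak u_{\mathbf C}$ with $\delta_u\theta=\bar\beta$. It kills $H^*(B)$, and it acts on $H^1(A)$ by contraction with $\bar\beta$. Since $u\,c_1(L)=0$, we obtain
$$\sum\bar\alpha_j\wedge\iota_{v_j}\Omega=0.\tag{4.1}$$
This holds first in cohomology, and then as an identity of antiholomorphic forms.

Let $\xi$ be the Euler field of $L$, and $v^\sharp$ the horizontal lift of $v$ for the Chern connection. The local fields
$$v^\sharp-\lambda\xi,\qquad d\lambda=\iota_v\Omega,$$
are holomorphic and commute. Indeed, $v^\sharp=v+v(\psi)\xi$ in a frame of squared norm $e^{-\psi}$, and $\lambda$ is antiholomorphic. These fields form a local system $K'$ of rank 3 on $A$.

The form $\sum\bar\alpha_j\otimes v_j^\sharp$ is antiholomorphic with values in $K'$, and it is closed by (4.1). Let $K$ and $\tilde\beta$ be the conjugates of $K'$ and of this form, pulled back to $M$, and let $\rho$ be conjugation. These objects are $\Gamma$-equivariant, because on each $A_b$ the metric of constant curvature is unique up to scale.

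The fields in $K'$ are holomorphic along the zero and infinity sections. Let $D$ be a vertical divisor and $\Phi$ the general fibre of its algebraic reduction. Let $T_D\subset T$ be the subtorus generated by differences of points in the image of $\Phi$ in $A$. By Lemma 4.3, $\bar\beta|_D$ takes values in $\operatorname{Lie}T_D$. This proves (b). Condition (a) follows from the next lemma, with $K_D$ the system of all fields without pole.

**Lemma 4.4.** *For general $x\in D$ and $v\in\operatorname{Lie}T_D$, the field $v^\sharp-\lambda\xi\in K'$ with $\lambda(x)=0$ has no pole along $D$.*

*Proof.* Let $T_0\ne0$ be the subtorus defined by the kernel of $c_1(L|_T)$. A non-algebraic 2-torus has at most one elliptic subgroup. So either $T_D\subset T_0$, or $T_D=T$ and $T_0$ is elliptic.

**Suppose $T_D\subset T_0$.** The elements of $\operatorname{Lie}T_0$ lift to $L|_{A_b}$. Since $B$ is projective, the lifts can be chosen meromorphically in $b$. Together with $\xi$, they make $M\to A/T_0$ a group fibration, to which Lemma 4.2 applies.

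Let $H'$ be the first homology of its open orbits. Along a period $\gamma$ of $T_0$, the connection has holonomy $e^{r_\gamma}$, with $r_\gamma$ imaginary and $dr_\gamma=\iota_\gamma\Omega$. The associated periodic field is $\gamma^\sharp-r_\gamma\xi$. Extend $r$ linearly to $H'_{\mathbf C}$.

At $x$, the space $\overline{F^0H'}$ consists of the $k$ such that $r_k(x)=0$ and the image $v$ of $k$ in $H_1(T_0,\mathbf C)$ is a $(1,0)$-vector. For such $k$, the field $\mathrm{per}(k)$ is the one in the statement. The image of $H_1(\Phi^\circ)$ in $H'$ is a mixed Hodge substructure that surjects onto $H_1(T_D,\mathbf Q)$. By strictness, it contains such a $k$ for every $v\in\operatorname{Lie}T_D$. Lemma 4.2 concludes this case.

**Suppose $T_D=T\ne T_0$.** Let $Z=f(D)$, a divisor of $B$. Then $A_Z\to Z$ has no proper horizontal subvariety. Otherwise Lemma 3.2 and (F2) would make $A_Z/T_0$ Moishezon, forcing $T_D\subset T_0$. In particular, $D$ dominates $A_Z$.

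Take local coordinates $(t,z)$ on $B$ with $Z=\{t=0\}$, linear coordinates $w$ on $T$, and a fibre coordinate $s$ on $L$. Put $e=\operatorname{ord}_Dt$ and $m=\operatorname{ord}_Ds$.

Suppose that $s^e/t^m$ is locally constant on general fibres of $D\to A_Z$. Taking norms then gives a nonzero meromorphic section of a power of $L^{\otimes e}(-mA_Z)|_{A_Z}$. Its divisor has a horizontal component, because $c_1(L|_T)\neq0$. This is impossible.

Hence $dt/t,\,dz,\,dw,\,ds/s$ form a basis of $\Omega^1_M(\log D)$ at a general point of $D$. The dual fields $\partial_w$ and $\xi$ are holomorphic there, and so is every field in $K'$. ∎

### 4.6. End of the proof

Lemma 4.1 now gives deformations $M_\beta$ for small $\beta\in F^1\Lambda$. We identify the cohomology groups of the $M_\beta^+$ by parallel transport.

Choose a simple nonzero quotient $V''$ of $V$. It is polarizable, or it is the homology of a basic torus. In either case $u_{V''}=0$, and $\mathfrak u$ kills $I(Y^\circ,V'')$. Denote images under $V\to V''$ by double primes, and put
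$$I_1=I(Y^\circ,V'')+\mathbf Q\theta''.$$
Then $\Lambda''=\mathfrak uI_1\subset I(Y^\circ,V'')$, and $I_1/\Lambda''$ is semisimple. So there is a rational tautological class $\theta_1\in I_1$ that is Hodge modulo $\Lambda''$.

**Claim.** *If $\vartheta\in F^0I_1$ is a complex tautological class, then $\vartheta+\overline{\beta''}$ lies in $F^0$ on $M_\beta$, for the appropriate sign convention in the gluing.*

The class $\vartheta$ defines an extension of logarithmic connections
$$0\to\mathcal V''\to\mathcal E\to\mathcal O_M\to0.$$
It lies in $F^0$ exactly when $\mathcal E/F^0\mathcal V''\to\mathcal O_M$ has a holomorphic section $\sigma$. On a smooth fibre, in a flat trivialization, $\sigma$ is the Albanese map followed by the projection, up to a constant. So the flow of $\rho(c_{xx'})$ changes $\sigma$ by $\overline{c''_{xx'}}$.

Reglue $\mathcal E$ by parallel transport along these flows, composed with translation by $-\overline{c''_{xx'}}$. Then $\sigma$ glues on $M_\beta$. Up to sign, the translation cocycle represents the pullback of $\overline{\beta''}$ from $Y^\circ$. This proves the claim.

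The projection $\Lambda''_{\mathbf R}\to(\Lambda'')^{-1,1}$ is surjective, and $\theta_1^{-1,1}$ belongs to its target. So there are rational classes $w\in\Lambda''$ with $(\theta_1+w)^{-1,1}$ arbitrarily small. The map $F^1\Lambda\to F^1\Lambda''$ is surjective, so we can choose a small $\beta$ with
$$\overline{\beta''}=(\theta_1+w)^{-1,1}.$$
By the claim, $\theta_1+w$ is a rational tautological Hodge class on $M_\beta$.

Apply Lemma 2.4. In type (E), $M_\beta\to Y$ is Moishezon, so §3.1 gives a cover of type (S). In types (C) and (L), either $a(M_\beta)>\dim B$, or $M_\beta$ maps onto a basic torus. ∎

## 5. Proof of Proposition 1.5

Let $M\to S$ be of type (S). Let $\bar S$ be the contraction of all curves of $S$; thus $\bar S=S$ if $S$ is a torus. It has at most rational double points, and its proper analytic subsets are finite. Write $p:M\to\bar S$.

### 5.1. A minimal reduction of the structure group

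Let $\mathcal O(1)$ be $\Gamma$-linearized and relatively very ample over $S$, and let $E$ be its direct image. Since $a(S)=0$, coherent sheaves on $S$ modulo torsion form a Tannakian category over $\mathbf C$. Let $J$ be the group of the subcategory generated by $E$.

There is a finite $\Gamma$-stable set of *special points* of $\bar S$, containing the singularities, over whose complement $S^\circ$ the sheaf $E$ is associated with a principal $J$-bundle $P$. Meromorphic maps between associated bundles come from $J$-maps, and subsheaves come generically from subrepresentations.

The Atiyah algebra $\operatorname{At}(P)\subset\operatorname{At}(E)$ is canonical, hence $\Gamma$-stable. It preserves the ideal of the graph of $M\to B_0$ in $\mathbf P(E)\times B_0$. So it acts on $(M,\mathcal O(1))$ over $S^\circ$, preserving the map to $B_0$.

By [Lin1, Lemmas 2.5, 4.1 and 4.9], $S$ has a $\Gamma$-equivariant algebraic approximation $\mathcal S\to\Sigma$ over a polydisc that is equivariantly trivial near the preimages of the special points. If $S$ is a surface, this deformation preserves $\operatorname{NS}(S)$.

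In the surface case, choose a relative symplectic form $\omega_t$. It is $\Gamma$-invariant, since otherwise $S/\Gamma$ would be algebraic. Moser's argument, applied equivariantly in uniformizing charts, lets us choose the trivializations at the special points so that $\omega_t$ is independent of $t$ in them.

Take a finite $\Gamma$-stable Stein cover $\{U_i\}$ of $\bar S$ in which each special point lies in exactly one member, a chart as above. The formal deformation is given by an invariant cocycle $(\phi_{ij})$ on the overlaps. All overlaps lie in $S^\circ$.

### 5.2. Lifting the deformation

**Lemma 5.1.** *If $S$ is a surface, $(\phi_{ij})$ lifts to a $\Gamma$-invariant formal cocycle of automorphisms generated by $\operatorname{At}(P)$.*

*Proof.* We proceed order by order. The obstruction has coefficients in $H^2(\bar S,\mathfrak j)$, where $\mathfrak j$ is a coherent extension of $\operatorname{ad}P$. By Serre duality, this space is dual to $\operatorname{Hom}(\mathfrak j,\mathcal O)$, which is contained in $((\operatorname{Lie}J)^\vee)^J$.

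The latter space is spanned by differentials of homomorphisms $\chi:J\to\mathbf G_m$ and $\chi:J\to\mathbf G_a$. Indeed, an invariant functional factors through the abelianization of $J^0$, and a multiple of an invariant character of $J^0$ extends to $J$ by transfer. So it suffices to show that the obstruction vanishes for each induced bundle $P_\chi$.

Two lifts for $P_\chi$ at a given order differ by a Čech 1-cocycle of functions on the deformed surface. Such cocycles extend to the next order, because $H^1(\mathcal O)$ is free over the base and commutes with base change. It is thus enough to find one lift for $P_\chi$ to all orders.

If $\chi$ is multiplicative, $P_\chi$ comes from a line bundle on $S$. It extends to $\mathcal S$, because $\operatorname{NS}(S)$ is preserved. The extension is a trivial deformation over each $U_i$, because the singularities of $\bar S$ are rational.

If $\chi$ is additive, $P_\chi$ is a class $e\in H^1(S^\circ,\mathcal O)$. Extend its local classes in $H^2_{\{x\}}(\mathcal O)$ constantly, using the chosen trivializations at the special points $x$. By the local cohomology sequence and duality, these classes come from a global torsor exactly when
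$$\sum_x\operatorname{Res}_x(\omega_t\,e)=0.$$
This sum is zero at $t=0$, and our choice of trivializations makes it independent of $t$. After adjusting by a class in $H^1(\mathcal O)$, we obtain the required deformation of $e$.

Finally, the lifts at each order form a nonempty affine space with a $\Gamma$-action. Averaging gives an invariant lift. ∎

If $S$ is a 3-torus, lift each $\phi_{ij}$ arbitrarily through $\operatorname{At}(P)$. The map $M\to B_0\times S$ is generically finite, so the induced automorphisms of $M$ are unique. They therefore form an invariant cocycle.

In both cases, regluing the sets $p^{-1}(U_i)$ gives an equivariant formal deformation of $M$, with maps to $\mathcal S$ and $B_0$. In the surface case, $\mathcal O(1)$ extends too.

The fibres of $M\to X$ have Moishezon components, so they have finite images in $\bar S$. Hence $p$ factors through the Stein factorization of $M\to X$, which inherits a locally trivial formal deformation. The same holds for $M\to X'$. Taking quotients by $\Gamma_0$ gives a formal deformation of $\mathfrak X$.

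### 5.3. Convergence

Let $\Delta$ be as in Proposition 2.2. Over $\Sigma\times\Delta\times\mathrm{Def}(M)$, consider the relative Douady space of deformations of the maps $M\to S$ and $M\to X'$. In the surface case, impose also the analytic condition that $c_1(\mathcal O(1))$ remains of type $(1,1)$.

We have constructed a formal section of this space over $\Sigma$. Artin's theorem [Art] gives an analytic section through the same point.

Take $t$ small with $S_t$ projective. In the surface case, $c_1(\mathcal O(1))$ is relatively ample on $M_t\to S_t$, so $M_t$ is projective. In the other case, $M_t$ is generically finite over $B_0\times S_t$. Since $M_t$ dominates $X_t$, the latter is Moishezon. ∎

## 6. Conclusion

### 6.1. Proof of Theorem 1.1

Mark $X$, and take the family over $\Delta$ given by Proposition 2.2. Let $\Delta_1\subset\Delta$ be a nonempty open set. By completeness, all sufficiently small deformations of a member over $\Delta_1$ occur over $\Delta_1$.

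Choose $t\in\Delta_1$ with $a(X_t)$ maximal. If $X_t$ is not Moishezon, apply Proposition 1.3 to it. In types (C) and (L), the algebraic dimension cannot increase, so Proposition 1.4 gives a member over $\Delta_1$ with a cover dominating a basic manifold. We may thus assume type (E) or (S). Proposition 1.4 reduces type (E) to type (S). Proposition 1.5 then gives a Moishezon member over $\Delta_1$.

So the Moishezon members are dense in $\Delta$. The family is $G$-equivariant and locally trivial by construction. ∎

### 6.2. An open problem

We do not treat non-normal varieties. Jiang's example is obtained by gluing along a K3 surface of algebraic dimension 0, which suggests the following question.

**Question 6.1.** Let $X$ be a variety in $\mathcal C$ of algebraic codimension at most 3. Suppose that no generically finite cover of a subvariety of its non-normal locus dominates a basic manifold. Does $X$ have a locally trivial algebraic approximation?

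## References

- [Art] M. Artin, *On the solutions of analytic equations*, Invent. Math. 5 (1968).
- [BGL] B. Bakker, H. Guenancia, C. Lehn, *Algebraic approximation and the decomposition theorem for Kähler Calabi–Yau varieties*, Invent. Math. 228 (2022).
- [Bin1] J. Bingener, *Offenheit der Versalität in der analytischen Geometrie*, Math. Z. 173 (1980).
- [Bin2] J. Bingener, *On deformations of Kähler spaces I*, Math. Z. 182 (1983).
- [Cam1] F. Campana, *Coréduction algébrique d'un espace analytique faiblement kählérien compact*, Invent. Math. 63 (1981).
- [Cam2] F. Campana, *Réduction d'Albanèse d'un morphisme propre et faiblement kählérien I, II*, Compositio Math. 54 (1985).
- [Cam3] F. Campana, *Orbifolds, special varieties and classification theory: an appendix*, Ann. Inst. Fourier 54 (2004).
- [Cam4] F. Campana, *Isotrivialité de certaines familles kählériennes de variétés non projectives*, Math. Z. 252 (2006).
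- [CKS] E. Cattani, A. Kaplan, W. Schmid, *$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure*, Invent. Math. 87 (1987).
- [Cla] B. Claudon, *Smooth family of tori and linear Kähler groups*, Ann. Fac. Sci. Toulouse 27 (2018).
- [Del] P. Deligne, *Un théorème de finitude pour la monodromie*, Progr. Math. 67 (1987).
- [Dum] S. Dumitrescu, *Meromorphic almost rigid geometric structures*, in Geometry, Rigidity, and Group Actions, Univ. Chicago Press (2011).
- [FF] O. Fujino, T. Fujisawa, *Variation of mixed Hodge structure and its applications*, arXiv:2304.00672.
- [FK] H. Flenner, S. Kosarew, *On locally trivial deformations*, Publ. RIMS 23 (1987).
- [Fuj1] A. Fujiki, *On the Douady space of a compact complex space in the category $\mathcal C$*, Nagoya Math. J. 85 (1982).
- [Fuj2] A. Fujiki, *Relative algebraic reduction and relative Albanese map for a fiber space in $\mathcal C$*, Publ. RIMS 19 (1983).
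- [Fuj3] A. Fujiki, *On the structure of compact complex manifolds in $\mathcal C$*, Adv. Stud. Pure Math. 1 (1983).
- [Gra] H. Grauert, *Der Satz von Kuranishi für kompakte komplexe Räume*, Invent. Math. 25 (1974).
- [HP] A. Höring, T. Peternell, *Minimal models for Kähler threefolds*, Invent. Math. 203 (2016).
- [HW] C. Hacon, P. Wang, *Algebraic approximation of minimal Kähler varieties*, arXiv:2612.29544.
- [Jia] Z. Jiang, *A threefold in Fujiki class $\mathcal C$ that admits no algebraic approximation*, arXiv:2612.38331.
- [Kas] M. Kashiwara, *A study of variation of mixed Hodge structure*, Publ. RIMS 22 (1986).
- [KK] M. Kashiwara, T. Kawai, *The Poincaré lemma for variations of polarized Hodge structure*, Publ. RIMS 23 (1987).
- [Kod] K. Kodaira, *On compact analytic surfaces II, III*, Ann. of Math. 77, 78 (1963).
- [Lin1] H.-Y. Lin, *Algebraic approximations of compact Kähler threefolds*, arXiv:1710.01083.
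- [Lin2] H.-Y. Lin, *Algebraic approximations of compact Kähler manifolds of algebraic codimension 1*, Duke Math. J. 170 (2021).
- [Nam] Y. Namikawa, *Projectivity criterion of Moishezon spaces and density of projective symplectic varieties*, Internat. J. Math. 13 (2002).
- [Pou] G. Pourcin, *Théorème de Douady au-dessus de $S$*, Ann. Scuola Norm. Sup. Pisa 23 (1969).
- [Ros] M. Rosenlicht, *Some basic theorems on algebraic groups*, Amer. J. Math. 78 (1956).
- [Sai] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).
- [SZ] J. Steenbrink, S. Zucker, *Variation of mixed Hodge structure I*, Invent. Math. 80 (1985).
- [Uen] K. Ueno, *Classification Theory of Algebraic Varieties and Compact Complex Spaces*, Lecture Notes in Math. 439 (1975).
- [Voi] C. Voisin, *On the homotopy types of compact Kähler and complex projective manifolds*, Invent. Math. 157 (2004).
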